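\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Uq}{\mathbf{U}_q}
\newcommand{\T}{\mathfrak{T}}
\newcommand{\SB}{\mathfrak{S}}
\newcommand{\QS}{\mathfrak{QS}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tR}{\tilde R}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fW}{{}^{\mathrm f}W}
\newcommand{\ul}[1]{\underline{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
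\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title{Soergel categories for $\Uq$-tilting modules at all roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe every block of tilting modules for the quantum group $\Uq(\mathfrak g)$ as an antispherical quotient of a category of multiplicative Soergel bimodules. The simple Lie algebra $\mathfrak g$, the ground field and the root of unity $q$ are arbitrary. In characteristic zero or good characteristic this gives a grading, a diagrammatic description and a character formula in terms of $p$-Kazhdan--Lusztig polynomials. We show that the last formula is false for $\mathfrak{sp}_6$ in characteristic two.
\end{abstract}

\maketitle
\tableofcontents

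\section{Introduction}

\subsection{The framework}

Let $\mathfrak g$ be a simple Lie algebra, $\kk$ a field of characteristic $p\geq0$, and $q\in\kk$ a root of unity whose square has order $\ell$. Our subject is the category $\T$ of tilting modules for Lusztig's quantum group $\Uq=\Uq(\mathfrak g)$ over $\kk$.

\subsubsection{Tilting modules and Hecke categories}

For $\mathfrak g=\mathfrak{sl}_2$ and $p=0$, Andersen and Tubbenhauer \cite{AT} identified the regular blocks of $\T$ with a quotient of the diagrammatic Hecke category of the infinite dihedral group. In particular these blocks are graded. The theorem has since been extended in several directions.

For reductive groups, which correspond to $q=1$ and $p>0$, Riche and Williamson \cite{RW1} conjectured an action of the affine Hecke category on the principal block and constructed it for $\mathrm{GL}_n$. They showed that it identifies tilting modules with an antispherical quotient. The action was obtained in general by Bezrukavnikov--Riche \cite{BR} and Ciappara \cite{Ci}. The tilting characters are given by $p$-Kazhdan--Lusztig polynomials \cite{AMRW,BGMRR,RW2}.

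For quantum groups over $\mathbb C$ the character formula goes back to Soergel \cite{So}. For roots of unity of odd order, Situ \cite{Si} and Losev \cite{Lo} described category $\mathcal O$ of the hybrid quantum group, and Vu \cite{Vu} embedded affine Soergel bimodules into quantum Harish-Chandra bimodules. Both \cite{Lo} and \cite{Vu} list even orders and positive characteristic among their future directions. The \emph{mixed case}, where $p>0$ and $\ell>1$, is understood for $\mathfrak{sl}_2$ \cite{STWZ} and, by work of Elias and Losev \cite{EL}, in type $A$. We are not aware of a description of $\T$, or of its characters, in the mixed case for general $\mathfrak g$.

\subsubsection{The results}

The category $\T$ is a sum of blocks $\T_\lambda$, indexed by the weights in a closed alcove for an affine Weyl group $W_\ell$. Let $W_I$ be the stabilizer of $\lambda$. We use Soergel bimodules in which the polynomial ring is replaced by the completed group algebra of a lattice. Let $\QS_I$ be their antispherical quotient of singular type $I$. We prove the following.

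\begin{itemize}
\item \emph{For all $\mathfrak g$, $\kk$, $q$ and $\lambda$ there is an equivalence $\QS_I\cong\T_\lambda$.} The tilting characters are alternating sums of ranks of indecomposable bimodules (Theorem~\ref{thm-main}). Even orders, small orders for which no regular block exists, and bad primes are all included.
\item \emph{If $p$ is zero or good for $\mathfrak g$, then every block is graded and diagrammatic}, and
\[
(T(w\cdot\lambda):\Delta(y\cdot\lambda))={}^pn_{y,w}(1)
\]
for $w$ longest in $wW_I$ (Theorem~\ref{thm-good}). Here ${}^pn_{y,w}$ is the antispherical $p$-Kazhdan--Lusztig polynomial. There is no condition on $\ell$.
\item \emph{The hypothesis on $p$ cannot be dropped.} For $\mathfrak{sp}_6$, $p=2$ and $\ell=3$ we find a Weyl multiplicity equal to $2$, while the $2$-Kazhdan--Lusztig polynomial gives $3$, or $1$ if the Cartan matrix is transposed (Theorem~\ref{thm-bad}).
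\end{itemize}

The last item contrasts with reductive groups, for which the formula holds for every prime \cite{RW2}. It shows that ordinary Soergel bimodules cannot replace the multiplicative ones in the first item.

\subsubsection{Whittaker coinvariants}

We follow Losev \cite{Lo} in using Whittaker coinvariants to embed deformed modules with Verma flags for Gaitsgory's hybrid quantum group \cite{Ga} into bimodules. The gluing in codimension one, and the idea of comparing different roots of unity, come from Andersen--Jantzen--Soergel \cite{AJS} and Fiebig \cite{Fi}. Multiplicative Soergel bimodules appear in Eberhardt's work \cite{Eb}, and we keep track of generic decompositions as Abe does \cite{Abe1}.

The main new ingredient is Proposition~\ref{prop-key}: over an arbitrary base, the Whittaker functional never kills a singular vector. We prove it by viewing singular vectors as twisted traces and reducing, through the quantum Frobenius map, to a theorem of Steinberg on regular elements. It gives full faithfulness at once. It also determines the essential image, which allows us to replace a small root of unity by a large one.

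\subsection{An outline of the paper}
\begin{itemize}
\item Section~\ref{sec-tilt} collects what we need about tilting modules and hybrid Verma modules.
\item Section~\ref{sec-soergel} introduces $\QS_I$ and bounds its hom-spaces.
\item Section~\ref{sec-whit} studies the Whittaker functor.
\item Section~\ref{sec-main} contains the three theorems above.
\end{itemize}

\section{The tilting category $\T$}\label{sec-tilt}

In this section we fix notation and recall known facts. Our conventions for quantum groups are those of \cite{Ja1}.

\subsection{Quantum groups at roots of unity}

Let $\Phi$ be the root system of $\mathfrak g$, with simple roots $\alpha_1,\dots,\alpha_n$, root and weight lattices $Q\subset X$, Weyl group $W$ and half sum of positive roots $\rho$. Short roots have $(\alpha,\alpha)=2$. Put $d_\alpha=(\alpha,\alpha)/2$, $d=\max d_\alpha$ and $v_i=v^{d_{\alpha_i}}$. We allow $\ell=1$.

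Let $\bO=\kk[[\hbar]]$ and $\bK=\kk((\hbar))$, with $v=q(1+\hbar)$. We consider $X$-graded modules of type $1$, finitely generated over the base, for Lusztig's divided power algebras $\Uq$, $\mathbf U_\bO$ and $\mathbf U_\bK$. The following facts are standard; see \cite{APW,RH,Ka,An} and \cite[Chapters II.B, II.E, II.H]{Ja2}.

\begin{itemize}
\item[(T1)] Over $\kk$ and $\bO$ there are Weyl and dual Weyl modules $\Delta(\nu)$ and $\nabla(\nu)$ for dominant $\nu$, with characters given by Weyl's formula. The group $\Ext^i(\Delta(\mu),\nabla(\nu))$ is the base ring for $i=0$, $\mu=\nu$, and is zero otherwise. Over $\bK$ these modules become the simple module $L_\bK(\nu)$, and the category is semisimple.
\item[(T2)] Tilting modules, that is, modules with both a $\Delta$- and a $\nabla$-filtration, are closed under tensor products and duals. A module with a $\nabla$-filtration is tilting iff $\Ext^1(-,\nabla(\nu))$ vanishes on it for all $\nu$. The indecomposable tilting $\Uq$-modules $T(\nu)$ are absolutely indecomposable and lift to $\bO$.
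\item[(T3)] A vector of weight zero killed by all $E_i^{(r)}$, $r>0$, is invariant. Hence graded maps commuting with all $E_i^{(r)}$ are module maps.
\end{itemize}

\subsection{The affine Weyl group and blocks}

For $\alpha>0$ and $j\in\ZZ$ put
\[
s_{\alpha,j}\cdot\mu=\mu-(\langle\mu+\rho,\alpha^\vee\rangle-j)\alpha .
\]
The group $W_\ell$ is generated by the $s_{\alpha,j}$ with $\ell\mid d_\alpha j$, and these are its reflections. Let $\theta$ be the highest root if $d\mid\ell$, and the highest short root otherwise. Then
\[
\bar C=\{\lambda\in X\mid (\lambda+\rho,\alpha_i)\geq0\text{ for all }i,\ (\lambda+\rho,\theta)\leq\ell\}
\]
is a fundamental domain. The simple reflections are $S=\{s_0,s_1,\dots,s_n\}$, where $s_0=s_{\theta,\ell/d_\theta}$. We put $\alpha_0=-\theta$ and $\alpha_0^\vee=-\theta^\vee$. The resulting affine Cartan matrix is twisted when $d\nmid\ell$.

The stabilizer of $\lambda\in\bar C$ is a finite standard parabolic subgroup $W_I$, with longest element $w_I$. Let $\fW$ be the set of $x\in W_\ell$ which are shortest in $Wx$. Then $x\cdot\lambda$ is dominant iff $xW_I\subset\fW$. The \emph{block} $\T_\lambda$ consists of the direct sums of the $T(x\cdot\lambda)$.

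We call $\ell$ \emph{large} if $0\in\bar C$ has trivial stabilizer and each $\{1,s\}$, $s\in S$, is the stabilizer of a weight in $\bar C$. Given $\ell$, the number $m\ell$ is large for all sufficiently big $m$ prime to $d$. Indeed, the numbers $(\omega_i,\theta)$, for $\omega_i$ the fundamental weights, have greatest common divisor $d_\theta$, which divides $\ell$.

\subsection{The hybrid quantum group}

Let $\bA=\ZZ[v^{\pm1},z_1^{\pm1},\dots,z_n^{\pm1}]$. Change one defining relation of the quantum group to
\[
[E_i,F_i]=\frac{z_iK_i-K_i^{-1}}{v_i-v_i^{-1}} .
\]
After adjoining the $z_i^{1/2}$ this is a rescaling of the usual algebra. Let $U^+$ be the $\ZZ[v^{\pm1}]$-algebra generated by the $E_i^{(r)}$. Let $U^-$ be the dual lattice in the negative part under the pairing of \cite[6.12]{Ja1}. We regard elements of $U^-$ as functionals on $U^+$. The Drinfeld double formula shows that $U^-$, $U^+$ and the $K_i^{\pm1}$ generate an $\bA$-algebra $H$ with a triangular decomposition. By the orthogonality of PBW bases \cite[8.29--8.30]{Ja1}, the lattice $U^-$ is contained in Lusztig's form.

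\begin{defn}(\textbf{Hybrid modules})
Let $A$ be a commutative $\bA$-algebra. A \emph{hybrid module} over $A$ is an $X$-graded $A\otimes_\bA H$-module on which $K_i$ acts in degree $\mu$ by $v^{(\mu,\alpha_i)}$, and whose weights lie below finitely many weights. A weight vector is \emph{singular} if all $E_i^{(r)}$, $r>0$, kill it. The \emph{Verma module} $M_A(\mu)$ is freely generated by a singular vector of weight $\mu$. The modules with a finite Verma flag form the category $\cF(A)$.
\end{defn}

For local $A$, the objects of $\cF(A)$ are the hybrid modules which are free of finite rank over $A\otimes U^-$. So $\cF(A)$ is closed under summands, and flags can be arranged with higher weights first. Modules for $\mathbf U_\bO$ are hybrid modules with $z_i=1$, and by (T3) they form a full subcategory. Hybrid modules can be tensored on the right with modules for Lusztig's form, using
\[
E_i\mapsto E_i\otimes1+z_iK_i\otimes E_i,\qquad F_i\mapsto F_i\otimes K_i^{-1}+1\otimes F_i .
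\]

For a word $(i_1,\dots,i_m)$, the coproduct formula for divided powers shows that
\[
\tau\longmapsto\sum_{\mathbf b}\tau\bigl(E_{i_1}^{(b_1)}\cdots E_{i_m}^{(b_m)}\bigr)\,x^{\mathbf b}
\]
is a homomorphism from $U^-$ to a twisted group algebra of $\ZZ^m$. This is Feigin's homomorphism. The word $(1,\dots,n)$ gives a graded homomorphism $\psi\colon U^-\to\bT$, where $\bT$ is a twisted group algebra of $Q$. It plays the role of Sevostyanov's Whittaker character \cite{Se}.

Let $\mathsf P$ be Kostant's partition function, and put $a_{\alpha,j}=z^\alpha v^{2d_\alpha j}-1$.

\begin{lem}\label{lem-verma}
Identify $M_A(\mu)$ with $A\otimes U^-$.
\begin{itemize}
\item[(a)] Let $\tau$ have weight $\mu-\beta$ and put $c_i=z_iv^{(2\mu+2\rho-\beta,\alpha_i)}$. Then
\begin{equation}\label{eq-action}
(E_i^{(r)}\tau)(x)=v^{-r(\mu,\alpha_i)}\sum_{a+b=r}(-c_i)^av_i^{a(r-1)}\,\tau(E_i^{(a)}xE_i^{(b)}).
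\end{equation}
If $\tau$ is singular, then $\tau(xE_i^{(r)})=c_i^r\tau(E_i^{(r)}x)$ for all $x$, $i$ and $r$.
\item[(b)] The pairing $U^+_\beta\times M_\bA(\mu)_{\mu-\beta}\to\bA$ given by the action has determinant, up to a unit,
\[
\prod_{\alpha>0}\prod_{r\geq1}\bigl(a_{\alpha,\langle\mu+\rho,\alpha^\vee\rangle-r}\bigr)^{\mathsf P(\beta-r\alpha)}.
\]
\item[(c)] If $A$ is a field, then $A\otimes U^-$ is a domain. A nonzero submodule of $M_A(\mu)$ meets every graded subspace whose dimension in heights $\leq r$ is at least $\mathrm{const}\cdot r^{|\Phi^+|}$ for large $r$. In particular, any two nonzero submodules meet.
\end{itemize}
\end{lem}

\begin{proof}
\textbf{(a).} Put $(\mathsf L\tau)(x)=\tau(E_ix)$ and $(\mathsf R\tau)(x)=\tau(xE_i)$. These operators commute. By \cite[6.15, 6.17]{Ja1} we have $E_i\tau=v^{-(\mu,\alpha_i)}(\mathsf R-c_i\mathsf L)\tau$. Each application of $E_i$ multiplies $c_i$ by $v_i^2$, so Gauss' binomial theorem gives \eqref{eq-action} over $\bA$, and hence over $A$. The last claim follows by induction on $r$ from $\sum_a(-1)^av_i^{a(r-1)}\genfrac{[}{]}{0pt}{}{r}{a}_i=0$.

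\textbf{(b).} Up to a monomial and a factor in $\mathbb Q(v)^\times$, this is the formula of De Concini and Kac \cite[Proposition~1.9]{DK}. By \eqref{eq-action} the pairing is polynomial in the $z_i$ and perfect over $\ZZ[v^{\pm1}]$ at $z=0$. So the missing factor is a unit.

\textbf{(c).} Two given nonzero elements have nonzero images under Feigin's homomorphism for a sufficiently long word, and its target is a domain. The dimension of $U^-$ in heights $\leq r$ is $cr^{|\Phi^+|}+O(r^{|\Phi^+|-1})$ with $c>0$. Therefore a nonzero graded left ideal has codimension $O(r^{|\Phi^+|-1})$ there.
\end{proof}

\section{Multiplicative Soergel bimodules}\label{sec-soergel}

We now define $\QS_I$. No representation theory is used in this section.

\subsection{Lattices and bimodules}

\begin{defn}(\textbf{Admissible lattices})
An \emph{admissible lattice} is a free abelian group $Y\supset Q$ of finite rank, together with extensions of the $\alpha_s^\vee$, $s\in S$, to $Y$. We require that for each $I\subsetneq S$ the $\alpha_s^\vee$, $s\in I$, are linearly independent in $\Hom(Y,\kk)$.
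\end{defn}

\begin{ex}\label{ex-lattice}
The lattice $Y=\ZZ^S$ is always admissible, where $X\supset Q$ is embedded by $\gamma\mapsto(\langle\gamma,\alpha_s^\vee\rangle)_s$ and the coroots are the coordinates. In type $A_n$ the weight lattice of $\mathrm{GL}_{n+1}$ is admissible. The lattice $X$ is admissible if $p$ is zero or good, since only bad primes divide the coefficients of $\theta^\vee$.
\end{ex}

Fix $Y$. The group $W_\ell$ acts on it by reflections. Let $R=\kk[[Y]]$ be the completion of the group algebra at its augmentation ideal. This is a power series ring, with maximal ideal $\fm$.

We also need a deformation. Put $\tilde Y=Y\oplus\ZZ\epsilon$, with $\alpha_s^\vee(\epsilon)=0$ and with $\alpha_0$ replaced by $-\theta-2\ell\epsilon$. Let $\tR=\kk[[\tilde Y]]=R[[\hbar]]$, where $e^\epsilon=1+\hbar$. It is an $\bA$-algebra by $z_i=e^{\alpha_i}$ and $v=q(1+\hbar)$, and $R$, $\bO$ and $\kk$ are quotients of it.

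The element $a_{\alpha,j}$ is a unit in $\tR$ unless $t=s_{\alpha,j}$ belongs to $W_\ell$. In that case we call it $a_t$. It equals $e^{\beta_t}-1$, where $\beta_t=\alpha+2d_\alpha j\epsilon$ is, up to sign, the root of $t$. Thus $t(f)\equiv f\bmod a_t$ for all $f\in\tR$. The $a_t$ are nonzero in $R$. They are pairwise coprime in $\tR$, because the $\beta_t$ are pairwise non-proportional. Everything in this section applies to both $R$ and $\tR$; a tilde indicates the second version.

\begin{defn}(\textbf{Bimodules})
Let $A$ be a domain with fraction field $\bF$, and $\Omega$ a set. An \emph{$\Omega$-lattice} is a free $A$-module $B$ of finite rank with a grading $\bF\otimes B=\bigoplus_{\omega\in\Omega}B^\omega$. Morphisms are $A$-linear maps preserving the grading. We write $\rk B^\omega$ for $\dim_\bF B^\omega$.

For $I\subsetneq S$ let $R^I$ be the ring of $W_I$-invariants. On a $W_\ell/W_I$-lattice over $R$, let $f\in R^I$ act from the right on $B^{xW_I}$ by $x(f)$. If this action preserves $B$, we call $B$ a \emph{bimodule of type $I$}.
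\end{defn}

Bimodules of type $\emptyset$ form a monoidal category under $\otimes_R$, which we write as juxtaposition. Let $R_x$ be $R$ placed in degree $x$, and put $B_s=R\otimes_{R^s}R$. For a word $\ul w=(s,\dots,s')$ put $B_{\ul w}=B_s\cdots B_{s'}$. If $\ul x$ is a reduced word for $x$, twisted multiplication gives a surjection $m_{\ul x}\colon B_{\ul x}\to R_x$. The gradings are obtained by inverting some of the $a_t$, so $B_{\ul w}$ is the reduction of $\tilde B_{\ul w}$ modulo $\hbar$.

\begin{lem}\label{lem-finite}
Let $I\subsetneq S$ and $Z_I=R\otimes_{R^I}R$.
\begin{itemize}
\item[(a)] $R$ is free of rank $|W_I|$ over $R^I$, and the ring $Z_I$ is local.
\item[(b)] For each reduced word $\ul u$ for $w_I$, the map $Z_I\to B_{\ul u}$, $f\otimes g\mapsto f\otimes1\otimes\dots\otimes1\otimes g$, is a split injection of bimodules.
\item[(c)] $Z_I$ has a filtration by sublattices with factors $R_u$, $u\in W_I$, in which Bruhat-larger elements come first.
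\end{itemize}
\end{lem}

\begin{proof}
Enlarging $Y$ by an index invertible in $\kk$ does not change $R$. So we may assume that $Y$ and $I$ form the root datum of a complex reductive group $G_I$ with simply connected derived subgroup and maximal torus $T$. By the Pittie--Steinberg theorem \cite{St2}, $\ZZ[Y]$ is free over $\ZZ[Y]^{W_I}$. Base change and completion give (a).

The bimodules $Z_I$ and $B_{\ul u}$ are base changes of the $T$-equivariant $K$-groups of the flag variety of $G_I$ and of its Bott--Samelson resolution; see \cite[Chapters 5 and 6]{CG}. The map in (b) is pullback. Pushforward splits it and is a bimodule map, by the projection formula. Bimodule maps preserve the gradings here, since $W_I$ acts faithfully on $R$. The classes of the opposite Schubert varieties give (c).
\end{proof}

Coarsening the grading gives a functor $\pi_*$ from type $\emptyset$ to type $I$. Its left adjoint is $\pi^*=-\otimes_{R^I}R$. We have $\pi^*\pi_*B=BZ_I$ and $\pi_*\pi^*B\cong B^{\oplus|W_I|}$. The extension $R^s\subset R$ is free of rank two, hence Frobenius. So $B\mapsto BB_s$ is self-adjoint, and $B_sB_s\cong B_s\oplus B_s$.

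\begin{defn}(\textbf{Soergel bimodules})
The category $\SB_I$ consists of the summands of finite direct sums of the $\pi_*B_{\ul w}$.
\end{defn}

This category is Krull--Schmidt, as $R$ is complete. By Lemma~\ref{lem-finite}(b), $\pi^*$ maps $\SB_I$ to $\SB_\emptyset$. The same statement gives, for any two reduced words for $x$, a morphism $B_{\ul x}\to B_{\ul x'}$ commuting with the maps to $R_x$. It suffices to construct it for a braid move, and there we project to $Z_{\{s,s'\}}$ and include again. We call these morphisms \emph{rex moves}.

\subsection{Lifting and indecomposable bimodules}

The next lemma is a version of Libedinsky's light leaves argument \cite{Li}. For $y<ys$ we have $R_yB_s\cong R_{ys}B_s$ and an exact sequence $0\to R_y\to R_yB_s\to R_{ys}\to0$, whose first map is induced by a morphism $R\to B_s$.

\begin{lem}\label{lem-lift}
Let $B\in\SB_\emptyset$.
\begin{itemize}
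\item[(a)] Every morphism $B\to R_x$ factors through $m_{\ul x}$, for each reduced word $\ul x$ for $x$.
\item[(b)] For $y<ys$ the following sequence is exact:
\begin{equation}\label{eq-ses}
0\to\Hom(B,R_y)\to\Hom(B,R_yB_s)\to\Hom(B,R_{ys})\to0 .
\end{equation}
\item[(c)] Reduction modulo $\hbar$ maps $\Hom(\pi_*\tilde B_{\ul w},\pi_*\tilde B_{\ul u})$ onto $\Hom(\pi_*B_{\ul w},\pi_*B_{\ul u})$. Its kernel consists of the multiples of $\hbar$. In particular, objects of $\SB_I$ lift to $\tR$.
\end{itemize}
\end{lem}

\begin{proof}
\textbf{(a).} By rex moves one reduced word for each $x$ suffices. We induct on the length of a Bott--Samelson word, the empty word being clear. Consider $f\colon BB_s\to R_x$, and write $\{x,xs\}=\{y<ys\}$. Let $g\colon B\to R_yB_s$ be the adjoint of $f$.

By induction, the composite of $g$ with $R_yB_s\to R_{ys}$ lifts to $B_{\ul y}B_s$. After subtracting the corresponding map, $g$ lands in $R_y$. It then lifts to $B_{\ul y}$, and hence to $B_{\ul y}B_s$. So $g$ factors through $m_{\ul y}B_s$, and $f$ factors through $B_{\ul y}B_sB_s\to R_yB_sB_s\to R_x$.

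Since $B_sB_s\cong B_s^{\oplus2}$, the map $f$ is a sum of maps factoring through $B_{\ul y}B_s\to R_yB_s\to R_x$. As $R_yB_s$ is a cyclic bimodule, the last arrow is a multiple of the multiplication map. So the composite is a multiple of $m_{\ul ys}$ if $x=ys$, and it factors through $m_{\ul y}$ if $x=y$.

\textbf{(b).} The surjectivity follows from (a) for the word $\ul ys$.

\textbf{(c).} By adjunction and Lemma~\ref{lem-finite}(b), surjectivity reduces to the spaces $\Hom(B_{\ul w},R_x)$. For these it follows inductively from \eqref{eq-ses}. The description of the kernel follows from freeness. Idempotents lift by completeness.
\end{proof}

Let $x$ be shortest in $xW_I$. Then $\pi_*B_{\ul x}$ has rank one in degree $xW_I$, so exactly one of its indecomposable summands is nonzero in that degree. We call it $B(x)$, or $B_x$ if $I=\emptyset$. Rex moves show that it does not depend on $\ul x$. Below we use that \emph{projecting} a lattice to a set of degrees, that is, taking its image there, is an additive functor to graded $R$-modules inside graded $\bF$-vector spaces.

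\begin{lem}\label{lem-top}
We have $\pi^*B(x)\cong B_{xw_I}$. Hence $\rk B(x)^{yW_I}=\rk B_{xw_I}^y$ for all $y$.
\end{lem}

\begin{proof}
Let $B'$ be a nonzero summand of $\pi^*B(x)$. Then $\pi_*B'$ is a nonzero sum of copies of $B(x)$, so $B'$ has a nonzero projection to the degrees in $xW_I$. The projection of $\pi^*B(x)$ to these degrees is $R_xZ_I$, which is indecomposable because $Z_I$ is local. So $\pi^*B(x)$ is indecomposable. By Lemma~\ref{lem-finite}(b) it is a summand of the Bott--Samelson bimodule of a reduced word for $xw_I$, and it is nonzero in degree $xw_I$.
\end{proof}

\subsection{The quotient $\QS_I$}

\begin{defn}(\textbf{The antispherical quotient})\label{defn-quot}
Let $\cI$ be the ideal of morphisms generated by
\begin{itemize}
\item the morphisms $f\cdot\mathrm{id}$ with $f\in\fm$, acting from the left;
\item the identities of the $\pi_*B_{\ul w}$ for which $\ul w$ starts with one of $s_1,\dots,s_n$.
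\end{itemize}
We put $\QS_I=\SB_I/\cI$ and write $\overline{\Hom}$ for hom-spaces modulo $\cI$.
\end{defn}

These two families correspond to the two dead-end relations of \cite{AT}. The ideal makes sense among all bimodules of type $I$, and it is preserved by $B\mapsto BB_s$.

Define numbers $n_x(\ul w)$ as follows. For the empty word put $n_x=\delta_{x,1}$. Put $n_x(\ul ws)=n_x(\ul w)+n_{xs}(\ul w)$ if $x,xs\in\fW$, and $n_x(\ul ws)=0$ otherwise.

\begin{prop}\label{prop-bound}
We have $\dim_\kk\overline{\Hom}(B_{\ul w},R_x)\leq n_x(\ul w)$.
\end{prop}

\begin{proof}
The empty word is clear. If $x\notin\fW$, the left side is zero by Lemma~\ref{lem-lift}(a). Now let $\{x,xs\}=\{y<ys\}$. Adjunction gives
\[
\overline{\Hom}(B_{\ul w}B_s,R_x)\cong\overline{\Hom}(B_{\ul w},R_yB_s)\cong\overline{\Hom}(B_{\ul w}B_s,R_{xs}).
\]
So these spaces vanish unless $x,xs\in\fW$. The sequence \eqref{eq-ses} stays exact in the middle modulo $\cI$. Indeed, by Lemma~\ref{lem-lift}(b), a morphism $B_{\ul w}\to R_{ys}$ in $\cI$ lifts to a morphism $B_{\ul w}\to R_yB_s$ in $\cI$. The claim follows by induction.
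\end{proof}

\section{The Whittaker functor}\label{sec-whit}

In this section we pass from hybrid modules to lattices, determine the image, and deduce that the order of $q$ can be enlarged.

\subsection{Singular vectors}

For a hybrid module $N$ consider the $X$-graded module $\bT\otimes_{U^-}N$. Multiplication by the standard basis elements of $\bT$ identifies its components within a coset of $Q$.

\begin{defn}(\textbf{Whittaker coinvariants})
Let $\V N$ be the sum of the components of $\bT\otimes_{U^-}N$ over a fixed set of representatives for $X/Q$. We write $\psi\colon N_\mu\to\V N$ for the resulting natural maps.
\end{defn}

The functor $\V$ commutes with base change and is exact on $\cF(A)$, and $\V M_A(\mu)=A$.

\begin{prop}\label{prop-key}
Let $A$ be any $\bA$-algebra, $N\in\cF(A)$ and $L$ any $A$-module. Then $\psi\colon(N\otimes_AL)_\nu\to\V N\otimes_AL$ is injective on singular vectors.
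\end{prop}

\begin{proof}
By induction on a flag we may take $N$ to be a Verma module. It suffices to show that $\psi$ and the $E_i^{(r)}$ together give a split injection of $M_\bA(\mu)_\nu$ into a finite free $\bA$-module. This can be checked modulo maximal ideals. So we may assume that $A=L=\kappa$ is the algebraic closure of a finite field. In particular $v\in\kappa$ is a root of unity. Let $\ell_i$ be the order of $v_i^2$.

\textbf{Reduction to the hyperalgebra.} The quantum Frobenius map is a surjection
\[
\mathrm{Fr}\colon U^+_\kappa\to U^*_\kappa,\qquad
E_i^{(r)}\mapsto\begin{cases}e_i^{(r/\ell_i)},&\ell_i\mid r,\\0,&\text{otherwise}.\end{cases}
\]
Here $U^*_\kappa$ is the positive part for the Cartan datum $i\circ j=\ell_i\ell_j(\alpha_i,\alpha_j)$, and all its parameters are $\pm1$. This is \cite[Theorem~35.1.7]{Lu}. The restrictions on small orders made there are unnecessary in finite type, as verified by Kaneda; see \cite[Section~3]{McG} and also \cite{Len}. The algebra $U^*_\kappa$ is a twist, by a bicharacter of its grading group, of the hyperalgebra of a maximal unipotent subgroup $N^*$ of an adjoint group $G^*$ with Weyl group $W$; see \cite[33.2]{Lu}.

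Let $Z\subset M_\kappa(\mu)$ be the space of functionals factoring through $\mathrm{Fr}$. It is $U^+$-stable by \eqref{eq-action}, and it grows like a positive multiple of $r^{|\Phi^+|}$. Suppose that $\psi$ kills a nonzero singular vector. Then it kills the submodule generated by this vector. By Lemma~\ref{lem-verma}(c) that submodule meets $Z$. The intersection is $U^+$-stable, so it contains a nonzero singular vector $\tau$.

By Lemma~\ref{lem-verma}(a), the homogeneous functional $\tau$ on $U^*_\kappa$ satisfies
\begin{equation}\label{eq-trace}
\tau(xy)=c(|y|)\,\tau(yx)
\end{equation}
for a character $c$ of the grading group. Moreover $\psi(\tau)=0$ says that $\tau(e_1^{(b_1)}\cdots e_n^{(b_n)})=0$, where $\beta=(b_1,\dots,b_n)$ is the degree of $\tau$. Twisting the product by a bicharacter $\phi$ multiplies $c(\gamma)$ by $\phi(\beta,\gamma)/\phi(\gamma,\beta)$, which is again a character of $\gamma$. So we may assume that $U^*_\kappa$ is the hyperalgebra.

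\textbf{The hyperalgebra case.} Now $\tau$ is a regular function on $N^*$ and a weight vector for the maximal torus $T^*$. Condition \eqref{eq-trace} reads $\tau(uu')=\tau(hu'h^{-1}u)$ for $u,u'\in N^*$ and some fixed $h\in T^*$. So the function $h^{-1}u\mapsto\tau(u)$ on $h^{-1}N^*$ is semi-invariant under conjugation by $B^*=T^*N^*$.

Let $x_i$ be the simple root subgroups. Our function vanishes at $g=h^{-1}x_1(1)\cdots x_n(1)$, since its value there is $\tau(e_1^{(b_1)}\cdots e_n^{(b_n)})$. The element $g$ lies in the double coset of the Coxeter element $s_1\cdots s_n$ for the opposite Borel subgroup. All elements of such a double coset are regular \cite[Remark~8.8]{St1}, so the centralizer of $g$ has dimension $n$. The $B^*$-orbit of $g$ therefore has dimension at least $\dim N^*$ and is dense in $h^{-1}N^*$. Hence $\tau=0$, a contradiction.
\end{proof}

Now let $A$ be a domain in which no $a_{\alpha,j}$ vanishes, with fraction field $\bF$. By Lemma~\ref{lem-verma}(b), Verma modules over $\bF$ are simple and are injective as graded $U^+$-modules. So $\cF(\bF)$ is semisimple. The isotypic decomposition of $\bF\otimes N$ makes $\V N$ an $X$-lattice for each $N\in\cF(A)$.

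\begin{cor}\label{cor-ff}
The functor $\V$ from $\cF(A)$ to $X$-lattices over $A$ is fully faithful.
\end{cor}

\begin{proof}
This is clear over $\bF$. So a morphism $\V N\to\V N'$ comes from a unique map $N\to\bF\otimes N'$. The image of $N$ in $N'\otimes\bF/A$ is killed by $\psi$. If it were nonzero it would contain a nonzero singular vector, contrary to Proposition~\ref{prop-key}.
\end{proof}

\subsection{The essential image}

For $A$ as above and $\nu\neq\mu$, the semisimplicity over $\bF$ identifies $\Ext^1(M_A(\nu),M_A(\mu))$ with the singular vectors of weight $\nu$ in $M_A(\mu)\otimes\bF/A$. For $\nu=\mu$ the group is zero.

\begin{lem}\label{lem-local}
Let $D$ be the localization of $\tR$ at a prime $\fp$ of height one, and let $\nu\neq\mu$. Then $M_D(\mu)\otimes\bF/D$ has no nonzero singular vectors of weight $\nu$, unless $a_t\in\fp$ and $\nu=t\cdot\mu<\mu$ for a reflection $t\in W_\ell$. In that case $\psi$ identifies these singular vectors with $a_t^{-1}D/D$.
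\end{lem}

\begin{proof}
Let $J\subset M_D(\mu)\otimes\bF/D$ be the radical of the pairing in Lemma~\ref{lem-verma}(b). It is $U^+$-stable and contains the singular vectors of weight $\nu$. The length of each weight space of $J$ is the valuation of the corresponding determinant.

At most one $a_t$ lies in $\fp$. So $J=0$ unless there is such a $t$ with $t\cdot\mu<\mu$. In that case $J$ has highest weight $t\cdot\mu$, and this weight space is singular and has the length of $D/a_tD$. By Proposition~\ref{prop-key} it embeds in $\bF/D$, so its image is $a_t^{-1}D/D$.

Suppose there is also a nonzero singular vector of weight $\nu<t\cdot\mu$. Passing to socles over $D$ gives singular vectors of both weights in $M_\kappa(\mu)$, where $\kappa$ is the residue field. The one of weight $t\cdot\mu$ generates $M_\kappa(t\cdot\mu)$, which is simple by Lemma~\ref{lem-verma}(b). By Lemma~\ref{lem-verma}(c) this simple module lies in the submodule generated in weight $\nu$, which is impossible.
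\end{proof}

Since $\bF/\tR$ embeds in $\bigoplus_\fp\bF/\tR_\fp$, Verma modules from different $W_\ell$-orbits have no extensions over $\tR$. Thus $\cF(\tR)=\bigoplus_{\lambda\in\bar C}\cF_\lambda$.

Let $\cC$ be the category of all hybrid modules over $\tR$, and $\cC^{\leq\gamma}$ the subcategory of those with weights $\leq\gamma$. The functor $N\mapsto N_\nu$ on $\cC^{\leq\gamma}$ is represented by the module induced from a truncation of $U^+$. So $\cC^{\leq\gamma}$ has a set of finitely generated projective generators with Verma flags. Consequently $\cC$ also decomposes into blocks $\cC_\lambda$, and $\T_\lambda\subset\cC_\lambda$.

\begin{defn}
Let $\cK_\lambda$ be the category of $W_\ell\cdot\lambda$-lattices $B$ over $\tR$ with the following two properties. We write $1_\mu$ for the projection to degree $\mu$.
\begin{itemize}
\item[(K1)] $B$ has a filtration by sublattices whose factors are free of rank one, in degrees $\mu_1,\mu_2,\dots$ from the bottom. If $i<j$ and $\mu_j=t\cdot\mu_i$ for a reflection $t\in W_\ell$, then $\mu_j\leq\mu_i$.
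\item[(K2)] Let $\fp$ have height one. If $\fp$ contains no $a_t$, then $B_\fp$ is stable under all $1_\mu$. If $a_t\in\fp$, then $B_\fp$ is stable under the projections to the orbits $\{\mu,t\cdot\mu\}$ and under all $a_t1_\mu$.
\end{itemize}
\end{defn}

\begin{prop}\label{prop-image}
The functor $\V\colon\cF_\lambda\to\cK_\lambda$ is an equivalence.
\end{prop}

\begin{proof}
A Verma flag gives (K1), and Lemma~\ref{lem-local} gives (K2). By Corollary~\ref{cor-ff} it remains to realize a given $B\in\cK_\lambda$. By induction on (K1) there is an exact sequence $0\to\V N'\to B\to\tR\to0$, with $N'\in\cF_\lambda$ and the quotient in some degree $\mu$. Lift the generator to $b\in B$, and put $b'=b-1_\mu b\in\bF\otimes\V N'$.

We first find, for each $\fp$ of height one, a singular vector $n_\fp\in N'_\mu\otimes\bF/\tR_\fp$ with $\psi(n_\fp)=b'$. If $b'\in\V N'_\fp$, which holds for almost all $\fp$, take $n_\fp=0$. Otherwise (K2) gives a reflection $t$ with $a_t\in\fp$ and $t\cdot\mu\neq\mu$, such that
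\[
b'\equiv1_{t\cdot\mu}b\pmod{\V N'_\fp},\qquad a_t1_{t\cdot\mu}b\in\V N'_\fp .
\]
By (K1) we have $t\cdot\mu>\mu$. By Corollary~\ref{cor-ff}, the homogeneous vector $a_t1_{t\cdot\mu}b$ comes from a morphism $M(t\cdot\mu)\to N'_\fp$ over $\tR_\fp$. Let $n_\fp$ be the image under this morphism of the singular vector of Lemma~\ref{lem-local} on which $\psi$ has the value $a_t^{-1}$.

Define $L$ by the exact sequence
\[
0\to\bF/\tR\to\bigoplus\nolimits_\fp\bF/\tR_\fp\to L\to0 .
\]
The image of $(n_\fp)$ in $N'\otimes L$ is singular and is killed by $\psi$. By Proposition~\ref{prop-key} it is zero. So $(n_\fp)$ comes from a singular vector $n\in N'_\mu\otimes\bF/\tR$ with $\psi(n)=b'$. The corresponding extension $N$ of $M(\mu)$ by $N'$ satisfies $\V N=\V N'+\tR(b'+1_\mu b)=B$.
\end{proof}

\subsection{Changing the root of unity}

Let $m$ be prime to $d$ and invertible in $\kk$, and let $q'\in\kk$ have a square of order $m\ell$. For $\mu\in X$ define $\mu'$ by $\mu'+\rho=m(\mu+\rho)$. Identify $W_\ell$ with $W_{m\ell}$ by $s_{\alpha,j}\mapsto s_{\alpha,mj}$. For $q'$ we use the same ring $\tR$, with $v=q'(1+\hbar)^{1/m}$. Primes indicate objects attached to $q'$.

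\begin{prop}\label{prop-indep}
There is an $\tR$-linear equivalence $\cC_\lambda\to\cC'_{\lambda'}$ which commutes with $\V$ on $\cF_\lambda$, sends $\nabla(\nu)$ to $\nabla(\nu')$, and restricts to an equivalence $\T_\lambda\to\T'_{\lambda'}$.
\end{prop}

\begin{proof}
The bijection $\mu\mapsto\mu'$ between the two orbits preserves the order and dominance, and the elements $a_t$ are the same for $q$ and $q'$. So $\cK_\lambda=\cK'_{\lambda'}$, and Proposition~\ref{prop-image} gives an equivalence $\cF_\lambda\to\cF'_{\lambda'}$.

\textbf{Extension to $\cC_\lambda$.} A morphism in $\cF_\lambda$ is surjective iff it is so on coinvariants for the augmentation ideal of $U^-$. The weight $\mu$ part of the coinvariants of $N$ is $(\V N)_{\geq\mu}/(\V N)_{>\mu}$, where the subscripts denote the sublattices of vectors supported in the indicated degrees. So our equivalence and its inverse preserve surjections.

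For $\gamma\in W_\ell\cdot\lambda$, the finitely generated projectives of $\cC_\lambda^{\leq\gamma}$ are the objects of $\cF_\lambda\cap\cC^{\leq\gamma}$ onto which every surjection in this subcategory splits. They are therefore matched. Morita theory gives equivalences $\cC_\lambda^{\leq\gamma}\to\cC_{\lambda'}^{\prime\,\leq\gamma'}$ extending the given one. These are compatible as $\gamma$ grows, and their union is the required equivalence.

\textbf{Dual Weyl modules.} By linearity the equivalence commutes with base change to $\bO$, $\bK$ and $\kk$. It matches the Verma modules over $\bK$, and hence their simple heads $L_\bK(\nu)$. Let $\nu$ be dominant and $m_\nu$ the generator of $L_\bK(\nu)$. The dual of the Weyl lattice is
\[
\nabla_\bO(\nu)=\{x\in L_\bK(\nu)\mid (U^+x)_\nu\subset\bO m_\nu\}.
\]
This is the largest subobject $N$ of $L_\bK(\nu)$ in $\cC$ for which $\Hom(M(\nu),N)$ is generated by the canonical map. So the $\nabla_\bO(\nu)$ are matched, and so are their reductions.

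\textbf{Tilting modules.} Let $0\to V'\to E\to V''\to0$ be an extension of hybrid modules over $\bO$, where $V'$ and $V''$ are $\mathbf U_\bO$-modules which are free over $\bO$. We claim that $E$ is a $\mathbf U_\bO$-module. Over $\bK$ the hybrid and Lusztig forms agree, so $\hat E=\mathbf U_\bO E$ is a lattice in $\bK\otimes E$. Put $\hat V'=\hat E\cap\bK V'$. Then $\hat E=E+\hat V'$, and $E$ is the kernel of a graded $U^+$-linear map $\hat E\to\hat V'/V'$. By (T3) this is a map of $\mathbf U_\bO$-modules, which proves the claim.

Thus the $\mathbf U_\bO$-modules with a $\nabla$-filtration are exactly the iterated extensions of the $\nabla_\bO(\nu)$ among hybrid modules over $\bO$. They are matched, together with their extension groups. By (T2) the tilting modules over $\bO$ are matched, and hence so are those over $\kk$.
\end{proof}

\subsection{Translation functors}

Assume in this subsection that $\ell$ is large. For $\lambda\in\bar C$ let $V$ be the indecomposable tilting $\mathbf U_\bO$-module with extremal weight $\lambda$. Tensoring with $V$ or $V^*$ and projecting to a block gives exact biadjoint functors
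\[
\cT_0^\lambda\colon\cC_0\to\cC_\lambda,\qquad\cT_\lambda^0\colon\cC_\lambda\to\cC_0 .
\]
They restrict to the usual translation functors on $\Uq$-modules. The usual calculation with weights \cite[II.7.7]{Ja2} gives $\cT_0^\lambda M(x\cdot0)\cong M(x\cdot\lambda)$. If $\lambda$ has stabilizer $\{1,s\}$ we put $\Theta_s=\cT_\lambda^0\cT_0^\lambda$.

Identify $W_\ell\cdot\lambda$ with $W_\ell/W_I$. Each object of $\cK_\lambda$ is a bimodule of type $I$, by (K2) and the congruences $t(f)\equiv f\bmod a_t$.

\begin{prop}\label{prop-trans}
There are isomorphisms $\V\cT_0^\lambda\cong\pi_*\V$ on $\cF_0$ and $\V\cT_\lambda^0\cong\pi^*\V$ on $\cF_\lambda$. In particular, $\V\Theta_sN\cong(\V N)\tilde B_s$ naturally in $N$.
\end{prop}

\begin{proof}
\textbf{Onto the wall.} Let $v_-$ generate the lowest weight space of $V$, of weight $\nu$. The map $n\mapsto n\otimes v_-$ is $U^-$-linear up to the automorphism $F_i\mapsto v^{-(\nu,\alpha_i)}F_i$, which extends to $\bT$. Composing with the block projection gives a natural transformation $\eta\colon\V\to\V\cT_0^\lambda$ on $\cC_0$. By naturality over $\bF$ it respects the gradings. By exactness and Nakayama's lemma, it suffices to show that $\eta$ is nonzero on each $M_\kk(x\cdot0)$.

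This holds if $x\cdot\lambda=x\cdot0+\nu$, and such $x$ exist. Indeed, $M(x\cdot\lambda)$ is then the top factor of $M(x\cdot0)\otimes V$, and the generator tensored with $v_-$ maps to its generator.

For any $x$ and $s$, the weights $x\cdot0$ and $xs\cdot0$ differ by a reflection. By Lemma~\ref{lem-local} and semicontinuity there is a nonzero map $g$, in one direction, between their Verma modules over $\kk$. It is injective by Lemma~\ref{lem-verma}(c), so $\cT_0^\lambda g\neq0$. By Proposition~\ref{prop-key}, both $\V g$ and $\V\cT_0^\lambda g$ are invertible. So $\eta$ is nonzero for $x$ iff it is nonzero for $xs$. Hence it is nonzero for all $x$.

\textbf{Out of the wall.} The unit $N\to\cT_0^\lambda\cT_\lambda^0N$ now gives a natural map $\pi^*\V N\to\V\cT_\lambda^0N$. By adjunction and Corollary~\ref{cor-ff}, it induces a bijection on morphisms into any object of $\cK_0$. So it is invertible whenever its source lies in $\cK_0$. By exactness we only have to check this for Verma modules, where the source is $\tR_x\tilde Z_I$.

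Choose $x$ in its coset so that $x\cdot0$ lies on the negative side of every reflection hyperplane through $x\cdot\lambda$. Then Lemma~\ref{lem-finite}(c) gives (K1). For distinct $y,y'\in xW_I$, the ideal generated by all $y(f)-y'(f)$ is generated by the $e^\gamma-1$ with $\gamma\in(1-y'y^{-1})\tilde Y$. It has height at least two unless $y'y^{-1}$ is a reflection $t$, and then it equals $(a_t)$ by admissibility. So after localizing at $\fp$, the algebra generated by the right action contains the operators listed in (K2).
\end{proof}

\section{Soergel categories for $\T$}\label{sec-main}

We now prove the results announced in the introduction. We write $|u|$ for the length of $u\in W$.

\subsection{$\QS_I$ and the tilting category}

\begin{thm}(\textbf{Soergel categories for $\T_\lambda$})\label{thm-main}
Let $\mathfrak g$, $\kk$ and $q$ be arbitrary, let $Y$ be admissible, and let $\lambda\in\bar C$ have stabilizer $W_I$.
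\begin{itemize}
\item[(a)] There is a $\kk$-linear equivalence $\cD\colon\QS_I\to\T_\lambda$. It sends $B(x)$ to $T(x\cdot\lambda)$ whenever $x$ is shortest in $xW_I$ and $x\cdot\lambda$ is dominant.
\item[(b)] If $w\cdot\lambda$ and $y\cdot\lambda$ are dominant and $w$ is longest in $wW_I$, then
\[
(T(w\cdot\lambda):\Delta(y\cdot\lambda))=\sum_{u\in W}(-1)^{|u|}\rk B_w^{uy}.
\]
\end{itemize}
\end{thm}

\begin{proof}
We prove the following four statements.
\begin{itemize}
\item[(i)] There are $\tilde P_{\ul w}\in\cF_\lambda$ with $\V\tilde P_{\ul w}\cong\pi_*\tilde B_{\ul w}$.
\end{itemize}
Given (i), put $P_{\ul w}=\tilde P_{\ul w}/\hbar$. Corollary~\ref{cor-ff} for $A=R$ identifies $\SB_I$ with the category of summands of sums of the $P_{\ul w}$.
\begin{itemize}
\item[(ii)] For each such summand $P$, the functor $\Hom(P,-)$ on $\T_\lambda$ is represented by an object $\cD P$.
\item[(iii)] The functor $\cD$ is full and has kernel $\cI$.
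\item[(iv)] For dominant $y\cdot\lambda$ we have $(\cD P:\Delta(y\cdot\lambda))=\sum_{u\in W}(-1)^{|u|}\rk(\V P)^{uyW_I}$.
\end{itemize}

\textbf{Large $\ell$: construction.} Let $\Theta_{\ul w}$ be the composite of the $\Theta_s$ along $\ul w$, with the first letter applied first. By Proposition~\ref{prop-trans} we can take $\tilde P_{\ul w}=\cT_0^\lambda\Theta_{\ul w}M_{\tR}(0)$ in (i).

Every $P$ is then a summand of some $M_R(0)\otimes V$ with $V$ tilting. By (T3) and adjunction,
\begin{equation}\label{eq-rep}
\Hom(M_R(0)\otimes V,V')=\Hom_{\Uq}(V,V')
\end{equation}
for all $\Uq$-modules $V'$. This proves (ii). It also proves fullness, since $\cD(\mathrm{id}\otimes f)=f$. By adjunction $\cD$ commutes with translation functors, so $\cD P_{\ul w}=\cT_0^\lambda\Theta_{\ul w}\kk$. The ideal $\fm$ acts as zero on tilting modules, and $\Theta_{s_i}\kk=0$ for $i\geq1$. Hence $\cD$ kills $\cI$.

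\textbf{Large $\ell$: the kernel.} First let $\lambda=0$. If $x,xs\in\fW$, the Weyl factors of $\Theta_s\Delta(x\cdot0)$ are $\Delta(x\cdot0)$ and $\Delta(xs\cdot0)$. If $x\in\fW$ and $xs\notin\fW$, this module is zero. So $(\Theta_{\ul w}\kk:\Delta(x\cdot0))=n_x(\ul w)$. Let $\ul u^{\mathrm{op}}$ be the reversed word. Adjunction and Proposition~\ref{prop-bound} give
\[
\dim\overline{\Hom}(B_{\ul w},B_{\ul u})\leq n_1(\ul w\,\ul u^{\mathrm{op}})=\dim\Hom_{\Uq}(\Theta_{\ul w}\kk,\Theta_{\ul u}\kk).
\]
Together with fullness, this shows that the kernel is $\cI$.

For general $\lambda$, let $P$ and $P'$ be Bott--Samelson modules in the block of $0$, and let $f\colon\cT_0^\lambda P\to\cT_0^\lambda P'$ satisfy $\cD f=0$. The adjoint $g\colon\cT_\lambda^0\cT_0^\lambda P\to P'$ factors through $\cT_\lambda^0f$, so $\cD g=0$. Its source corresponds to $(\V P)Z_I\in\SB_\emptyset$, by Proposition~\ref{prop-trans}. Thus $g\in\cI$ by the regular case. The functor $\cT_0^\lambda$ is $R$-linear and preserves the objects generating $\cI$. Since $f$ factors through $\cT_0^\lambda g$, we get $f\in\cI$.

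\textbf{Large $\ell$: characters.} By Lemma~\ref{lem-lift}(c), $P$ lifts to a summand $\tilde P$ of some $M_{\tR}(0)\otimes V$, with $V$ tilting over $\bO$. Put $\nu=y\cdot\lambda$. By \eqref{eq-rep}, its analogues over $\bO$ and $\bK$, and (T1), the module $\Hom(\tilde P,\nabla_\bO(\nu))$ is free and compatible with base change to $\kk$ and $\bK$. So
\[
(\cD P:\Delta(\nu))=\dim_\kk\Hom(P,\nabla(\nu))=\dim_\bK\Hom(\tilde P_\bK,L_\bK(\nu)).
\]
The parameter $v\in\bK$ is not a root of unity. Hence $M_\bK(0)$ is projective in the usual category $\mathcal O$ for $\mathbf U_\bK$, and so is $\tilde P_\bK$. BGG reciprocity and Weyl's character formula express the last dimension as $\sum_u(-1)^{|u|}(\tilde P:M(u\cdot\nu))$. This is (iv).

\textbf{Arbitrary $\ell$.} Choose $m$ prime to $d$ and invertible in $\kk$ such that $m\ell$ is large. If $\kk$ contains a suitable $q'$, then Proposition~\ref{prop-indep} transports (i)--(iv) from $q'$ to $q$.

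In general $q'$ lies in a finite extension $\kk'$ of $\kk$, say of degree $r$, so (i)--(iv) hold over $\kk'$. Restriction of scalars shows that $(\pi_*\tilde B_{\ul w})^{\oplus r}$ lies in the image of $\V$. This image is closed under summands, so (i) holds over $\kk$. Tilting modules over $\kk'$ are defined over $\kk$ by (T2). Hence $\Hom(P,-)^{\oplus r}$ is representable on $\T_\lambda$, and so is its summand $\Hom(P,-)$. This is (ii). The functor $\cD$ commutes with extension of scalars, so (iii) and (iv) descend.

\textbf{Conclusion.} Let $x$ be as in (a). By fullness, $\cD B(x)$ is indecomposable or zero. The degrees of $B(x)$ are cosets $yW_I$ with $y\leq x$. If $y\cdot\lambda$ is dominant and $y$ is shortest in $yW_I$, then $uy\geq y$ is shortest in $uyW_I$ for all $u\in W$. So by (iv), $\Delta(x\cdot\lambda)$ occurs once in $\cD B(x)$, and all other factors are $\Delta(y\cdot\lambda)$ with $y<x$. By induction on the Bruhat order, no $T(y\cdot\lambda)$ with $y<x$ has the factor $\Delta(x\cdot\lambda)$. Hence $\cD B(x)\cong T(x\cdot\lambda)$. This proves (a), and (b) follows from (iv) and Lemma~\ref{lem-top}.
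\end{proof}

\begin{cor}
For fixed $\mathfrak g$ and $\kk$, the category $\T_\lambda$ depends up to equivalence only on $I$ and on whether $d$ divides $\ell$.
\end{cor}

\begin{proof}
Only these data enter the definition of $\QS_I$.
\end{proof}

\begin{cor}(\textbf{Hecke action})\label{cor-action}
If $\ell$ is large, then $\SB_\emptyset$ acts monoidally from the right on the principal block of finite-dimensional $\Uq$-modules, with $B_s$ acting by $\Theta_s$.
\end{cor}

\begin{proof}
By Propositions~\ref{prop-image} and~\ref{prop-trans}, the tensor product defines such an action of $\tilde\SB_\emptyset$ on $\cF_0$. The functors $\Theta_{\ul w}$ are exact and preserve direct sums, and each $\cC_0^{\leq\gamma}$ has projective generators in $\cF_0$. So natural transformations between them extend uniquely to $\cC_0$. On $\Uq$-modules $\hbar$ acts as zero, and Lemma~\ref{lem-lift}(c) gives the claim.
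\end{proof}

\subsection{Gradings and diagrams}

Suppose that $p$ is zero or good. Take for $Y$ the weight lattice of $\mathrm{GL}_{n+1}$ in type $A_n$, and $Y=X$ otherwise. Then $W_\ell$ acts on $Y$ through $W$. Let $R^{\mathrm{gr}}=\mathrm{Sym}(Y\otimes\kk)$, with generators in degree two. Repeating the definitions of Section~\ref{sec-soergel} with $R^{\mathrm{gr}}$ and homogeneous morphisms gives graded categories $\SB_I^{\mathrm{gr}}$ and $\QS_I^{\mathrm{gr}}$; compare \cite{Abe1,Abe3}.

Our realization is the base change of an integral one, and its roots and coroots are nonzero. For such realizations, Abe's theorem \cite{Abe1,Abe2} identifies $\SB_\emptyset^{\mathrm{gr}}$ with the diagrammatic Hecke category of Elias and Williamson \cite{EW}. Thus $\QS_\emptyset^{\mathrm{gr}}$ is the diagrammatic antispherical category of \cite{RW1}. Morphisms in $\SB_I^{\mathrm{gr}}$ are morphisms $B_{\ul w}Z_I\to B_{\ul u}$, so they are given by diagrams as well.

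The $p$-Kazhdan--Lusztig polynomials \cite{JW} satisfy ${}^ph_{y,w}(1)=\rk(B_w^{\mathrm{gr}})^y$. For $y,w\in\fW$ their antispherical versions satisfy
\begin{equation}\label{eq-pn}
{}^pn_{y,w}(1)=\sum_{u\in W}(-1)^{|u|}\,{}^ph_{uy,w}(1).
\end{equation}

\begin{thm}(\textbf{Diagram categories for $\T_\lambda$})\label{thm-good}
Let $p$ be zero or good for $\mathfrak g$, and let $q$ and $\lambda$ be arbitrary.
\begin{itemize}
\item[(a)] $\T_\lambda$ is equivalent to the category obtained from $\QS_I^{\mathrm{gr}}$ by allowing morphisms of all degrees.
\item[(b)] If $w\cdot\lambda$ and $y\cdot\lambda$ are dominant and $w$ is longest in $wW_I$, then
\[
(T(w\cdot\lambda):\Delta(y\cdot\lambda))={}^pn_{y,w}(1).
\]
\end{itemize}
\end{thm}

\begin{proof}
We construct a $W$-equivariant section $\sigma$ of $\fm\to\fm/\fm^2=Y\otimes\kk$. In type $A$ we send each standard basis vector $\varepsilon_i$ to $e^{\varepsilon_i}-1$. In the other types put
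\[
\sigma(\gamma)=\frac1c\sum_{\xi\in\Xi}(\gamma,\xi)\,e^\xi,\qquad c=\frac{|\Xi|\,(\xi,\xi)}{n}.
\]
Here the $W$-orbit $\Xi$ is $\{\pm\varepsilon_i\}$ in types $B$, $C$, $D$, and the set of short roots in the exceptional types. Then $c\in\{2,4\}$ in the classical types, and $c=6,12,24,36,60$ for $G_2,F_4,E_6,E_7,E_8$. So only bad primes occur in denominators. The identities $\sum_\xi\xi=0$ and $\sum_\xi(\gamma,\xi)\xi=c\gamma$ show that $\sigma$ is a section.

Thus $R$ is $W_\ell$-equivariantly isomorphic to the completion of $R^{\mathrm{gr}}$. Under this isomorphism $B_{\ul w}=R\otimes_{R^{\mathrm{gr}}}B_{\ul w}^{\mathrm{gr}}$. By flatness, the hom-spaces between the $\pi_*B_{\ul w}$ are the completions of the graded ones, so the two agree modulo $\cI$. A finite-dimensional graded algebra with local degree zero part is local. Hence indecomposable graded bimodules remain indecomposable after completion. Both claims now follow from Theorem~\ref{thm-main} and \eqref{eq-pn}.
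\end{proof}

In particular, for these $p$ the action of Corollary~\ref{cor-action} is an action of the diagrammatic Hecke category. For $\mathfrak g=\mathfrak{sl}_2$, $p=0$ and $I=\emptyset$, part (a) is, up to conventions, the presentation of \cite{AT}.

\subsection{Bad characteristic}

The polynomials ${}^pn_{y,w}$ are defined for every $p$, by parity sheaves on the flag variety of the Kac--Moody group with our affine Cartan matrix \cite{JMW,RW1}. One may therefore ask whether Theorem~\ref{thm-good}(b) holds in general. It does not. The example comes from the cone over the Veronese surface in the Lagrangian Grassmannian. The unusual behaviour of that variety for $p=2$ is known; see \cite{Ba}.

\begin{thm}(\textbf{A counterexample})\label{thm-bad}
Let $\mathfrak g=\mathfrak{sp}_6$, $p=2$ and $\ell=3$. In the standard coordinates $\varepsilon_1,\varepsilon_2,\varepsilon_3$ we have
\[
(T(7,3,1):\Delta(5,3,1))=2 .
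\]
The corresponding number ${}^2n_{y,w}(1)$ is $3$. For the transposed affine Cartan matrix it is $1$.
\end{thm}

\begin{proof}
Here $\rho=(3,2,1)\in Q$, $\theta=\varepsilon_1+\varepsilon_2$ and $\alpha_3=2\varepsilon_3$. We use $Y=\ZZ^S$. Let $\lambda+\rho=(1,1,1)$, so that $I=\{s_1,s_2\}$. Let $y\in W_\ell$ act on $\rho$-shifted weights by $\xi\mapsto3\rho-\xi$. Then $y$ is shortest in $yW$, and $yW\subset\fW$. Put $x=ys_1s_2s_3$ and $w=xw_I$. We find $y\cdot\lambda=(5,3,1)$ and $x\cdot\lambda=(7,3,1)$.

\textbf{Reduction to the finite Weyl group.} For $1\neq u\in W$, all elements of $uyW$ are longer than $y$. So the degree $uyW_I$ does not occur in $\pi_*(B_{\ul y}B_{s_1}B_{s_2}B_{s_3})$. By Theorem~\ref{thm-main} and Lemma~\ref{lem-top}, our multiplicity is $\rk B(x)^{yW_I}$.

Put $B'=B(s_1s_2s_3)$. Then $B(x)$ is a summand of $B_{\ul y}\otimes_RB'$. The projection of the latter to the degrees in $yW$ is $R_y\otimes_RB'$, which is indecomposable. So this is also the projection of $B(x)$, and we have to compute $\rk(B')^{W_I}$.

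\textbf{The $K$-theoretic calculation.} The Schubert variety of $s_1s_2s_3$ in $\mathrm{Sp}_6/P_I$ is resolved by a $\mathbb P^1$-bundle $\mathcal X=\mathbb P(\mathcal O\oplus\mathcal L)$ over $\mathbb P^2$, one section of which is contracted to the base point. The weights of $\mathcal L$ at the fixed points form the $W_I$-orbit $\{2\varepsilon_i\}$ of $\alpha_3$. The Bott--Samelson variety maps birationally to $\mathcal X$. So $K=R\otimes K_T(\mathcal X)$ is a summand of $\pi_*(B_{s_1}B_{s_2}B_{s_3})$. Restriction to the two disjoint sections gives
\[
K=\{(f,g)\in D\oplus D\mid f-g\in(1-t^2)D\},\qquad D=R[t]\Big/\prod_{i=1}^3(t-e^{\varepsilon_i}).
\]
The first copy of $D$ lies in degree $W_I$. The second is spread over the three distinct degrees $s_3W_I$, $s_2s_3W_I$ and $s_1s_2s_3W_I$, and it is indecomposable because $D$ is local. Hence $K$ is the sum of $B'$ and $r$ copies of $R$ in degree $W_I$.

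The number $r$ is the rank modulo $\fm$ of the composition pairing between morphisms $K\to R$ and $R\to K$. These form the modules $\Hom_R(D,R)$ and $(1-t^2)D$. So $r$ is the rank of multiplication by $1-t^2=(1-t)^2$ on $\kk[t]/(t-1)^3$, which is $1$. The multiplicity is therefore $3-1=2$.

\textbf{The cohomological calculation.} In \eqref{eq-pn} only $u=1$ contributes, for the same reason as above. As $w$ is longest in $wW_I$, the number ${}^2h_{y,w}(1)$ is the dimension of the stalk at $yW_I$ of the indecomposable parity sheaf on the Schubert variety of $xW_I$. Over the open cell attached to $yW$, this variety is the product of an affine space and the Schubert variety of $s_1s_2s_3$.

By \cite[Section~3]{JMW}, the stalk has dimension $3-r'$, where $r'$ is the rank of the intersection form of the contracted section. This form is multiplication by $c_1(\mathcal L)$ on $H^*(\mathbb P^2,\kk)$. Since $c_1(\mathcal L)$ is twice a generator, $r'=0$. For the transposed Cartan matrix $c_1(\mathcal L)$ is a generator, and $r'=2$.
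\end{proof}

\begin{rem}
The formula in Theorem~\ref{thm-main}(b) involves neither $\lambda$ nor the value of $\ell$. So the same discrepancy occurs in the regular blocks of $\Uq(\mathfrak{sp}_6)$ for $p=2$ and every odd $\ell\geq7$. Two questions in bad characteristic are not answered here: for which other pairs $(\mathfrak g,p)$ Theorem~\ref{thm-good}(b) fails, and whether $\T$ still admits a useful grading.
\end{rem}

\end{document}
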